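# No continuous symmetry breaking under anticorrelated random fields in dimension at most four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h$ be a stationary Gaussian field on $\mathbb Z^d$, acting as a magnetic field on spins with $O(n)$ symmetry, $n\ge2$. When $h$ is a white noise and $d\le4$, there is no spontaneous magnetization. When the spectral density $f$ of $h$ vanishes at the origin, the Imry–Ma argument and spin-wave theory predict instead that order can survive. We prove that it does not. If $f$ is positive almost everywhere and mildly regular, the magnetization vanishes for $d\le4$, at every temperature including zero, however fast $f$ decays at the origin. The result covers classical and quantum spins. Anticorrelation suppresses the first Wiener chaos of the free energy, but we show that in a magnetized state some higher chaos would still fluctuate too much. When $f$ vanishes on an open set, we prove in dimension three that the second and third chaoses make the ferromagnetic ground state unstable.

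## 1. Introduction

Let $h=\{h_x\}_{x\in\mathbb Z^d}$ be a centered stationary Gaussian field with values in $\mathbb R^n$, $n\ge 2$, whose coordinates are independent and have a common spectral density $f$ on the torus $\mathbb T^d$. The field is called *anticorrelated*, or *hyperuniform*, if $f(0)=0$. It is called *stealthy* if $f$ vanishes near the origin [13]. The basic example is
$$f(\xi)=\lambda(\xi)^s,\qquad \lambda(\xi)=\sum_{i=1}^d2(1-\cos\xi_i),\qquad s>0. \tag{1.1}$$
Consider now unit spins $\sigma_x\in\mathbb R^n$ with formal Hamiltonian
$$-\sum_{x\sim y}\sigma_x\cdot\sigma_y-\varepsilon\sum_xh_x\cdot\sigma_x .$$
We ask whether these spins can order when $d\le4$.

Imry and Ma [9] compared the cost $L^{d-2}$ of rotating the spins in a box of side $L$ with the fluctuation of $\sum h_x$ over that box. For white noise the fluctuation is $L^{d/2}$, which excludes order when $d\le4$. This was proved by Aizenman and Wehr [1], extended to quantum spins in [2], and quantified by Dario, Harel and Peled [5]. These theorems concern independent disorder. If $h=k*W$ with $W$ a white noise, the observable coupled to $W$ has spatial average $\hat k(0)$ times the magnetization. Its vanishing carries no information when $f(0)=0$.

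For anticorrelated fields, the heuristics point the other way. Ikeda [8] conjectured that anticorrelation lowers the lower critical dimension. For a static field with $f(\xi)\asymp|\xi|^{2s}$ he obtained, both by dimensional analysis and by the Imry–Ma argument, the value
$$d_\ell=4-2\min(s,1/2). \tag{1.2}$$
Linear spin-wave theory predicts still more order. At zero temperature it gives the magnetization
$$1-\frac{n-1}{2}\,\varepsilon^2\int_{\mathbb T^d}\frac{f}{\lambda^2}, \tag{1.3}$$
hence an ordered phase whenever $d>4-2s$. For Ising spins, Schwartz, Villain, Shapir and Nattermann [12] argued that anticorrelation changes the behavior at zero temperature. They also argued that, at positive temperature, entropy regenerates an uncorrelated random field. We know of no rigorous result for continuous spins when $f(0)=0$.

We shall show that the equilibrium predictions (1.2) and (1.3) are false. For every $s>0$ there is no magnetization when $d\le4$, even at zero temperature. The same holds if $f$ vanishes to infinite order at the origin.

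As in [1], we confront an upper bound on a free energy difference with a central limit theorem. To do so we expand the difference in Wiener chaos. Its variance per site is a series $\sum_{q\ge1}\Sigma_q^2$. The Imry–Ma argument sees only $\Sigma_1^2$, which equals $\varepsilon^2f(0)$ times the squared magnetization. We prove that the whole series vanishes when $d\le4$. When $f>0$ almost everywhere, the vanishing of the terms of order $q\ge2$ forces a certain random field to be deterministic, and this is impossible in a magnetized state. A rigidity statement of a related kind, for independent disorder in the plane, appears in [5].

Section 2 defines the model and Section 3 states the results. The chaos decomposition is given in Section 4 and estimated in Section 5. Its leading terms at weak disorder are computed in Section 6. The theorems are proved in Section 7, and Section 8 collects technical lemmas.

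## 2. The field and the magnetization

We write $\|x\|=\max_i|x_i|$, $\Lambda_L=\{x\in\mathbb Z^d:\|x\|\le L\}$, and $\|\cdot\|_2$ for the norm of $L^2(\mathbb P)$. Integrals on $\mathbb T^d$ are taken with respect to normalized Haar measure.

Let $W_{j,y}$, $1\le j\le N$, $y\in\mathbb Z^d$, be independent standard Gaussian vectors in $\mathbb R^n$. Given real filters $k=(k_1,\dots,k_N)$, set
$$h_x=\sum_{j,y}k_j(x-y)W_{j,y},\qquad f=\sum_j|\hat k_j|^2,\qquad r(x)=\mathbb E[h^1_xh^1_0].$$
Let $\tau_z$ be the shift $(\tau_zW)_{j,y}=W_{j,y+z}$. A field $U$ of functions of $W$ is *stationary* if $U_x=U_0\circ\tau_x$.

The spins are either *classical*, $\sigma_x\in\mathbb S^{n-1}$, or *quantum*, in which case $n=3$ and $\sigma_x$ is a spin-$S$ operator divided by $S$. Let $J$ be an even function on $\mathbb Z^d$ with finite support. For finite $B\subset\mathbb Z^d$, $\eta\in(\mathbb R^n)^B$ and $0<\beta<\infty$, put
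$$H_B^\eta=-\sum_{\{x,y\}\subset B,\ x\ne y}J(x-y)\,\sigma_x\cdot\sigma_y-\sum_{x\in B}\eta_x\cdot\sigma_x,\qquad F_B(\eta)=\beta^{-1}\log\operatorname{tr}e^{-\beta H_B^\eta}.$$
Here $\operatorname{tr}$ is the normalized integral or the normalized trace. For $\beta=\infty$, $F_B(\eta)$ is minus the ground state energy.

Cutting a bond changes $F_B$ by a bounded amount. Hence the limit
$$p(b)=\lim_{L\to\infty}|\Lambda_L|^{-1}\,\mathbb EF_{\Lambda_L}(\varepsilon h+be_1)$$
exists. It is convex and even in $b$, and it is unchanged if $e_1$ is replaced by another unit vector. The *magnetization* is the right derivative
$$m(\varepsilon,b)=p'(b+),\qquad b\ge0,$$
and $m(\varepsilon,0)$ is the *spontaneous magnetization*.

## 3. Main results

We work under the following hypotheses.

**Assumptions A.**

1. $d\le4$, $n\ge2$, $\beta\in(0,\infty]$, and the spin system is as in Section 2.
2. $k\not\equiv0$, and $\sum_x\|x\|^\gamma|k(x)|^2<\infty$ for some $\gamma>d$.

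They imply that $k$ is summable, so that $f$ is continuous.

### 3.1. The spectral density is positive almost everywhere

**Theorem 3.1.** *Suppose that Assumptions A hold and that $f>0$ almost everywhere. Then $m(\varepsilon,0)=0$ for every $\varepsilon>0$. For classical spins in the field $\varepsilon h$ one has moreover, almost surely,*
$$\sup_{\partial}\Big\langle\,\Big||\Lambda_L|^{-1}\sum_{x\in\Lambda_L}\sigma_x\Big|\,\Big\rangle^{\partial}_{\Lambda_L}\longrightarrow0\qquad\text{as }L\to\infty. \tag{3.1}$$
*The supremum is over all boundary conditions $\partial$. The bracket is the Gibbs average, or the value at any minimizer if $\beta=\infty$.*

*Proof.* See Section 7.1. ∎

In the physical dimensions, the hypothesis can be put on the covariance alone.

**Corollary 3.2.** *Let $d\le3$, and let $h$ be any field as in Section 1 with $\sum_x\|x\|^4|r(x)|<\infty$ and $f>0$ almost everywhere. Then the conclusions of Theorem 3.1 hold. In particular, they hold for every nonzero such field with finite range of dependence.*

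*Proof.* By Lemma 8.3, $h$ has a representation satisfying Assumptions A with $\gamma=4$. A nonzero trigonometric polynomial is nonzero almost everywhere. ∎

**Examples.**

1. For (1.1), take $\hat k=\lambda^{s/2}$. This function lies in the Sobolev space $H^t(\mathbb T^d)$ for $t<s+d/2$, so any $\gamma\in(d,d+2s)$ is admissible. This disproves (1.2) for equilibrium states. We make no claim about the time-dependent noises also considered in [8].
2. One can take any nonzero filter of finite support, such as a discrete gradient or Laplacian, or $\hat k=e^{-1/\lambda}$.
3. Reversing the spins on one sublattice turns the classical nearest-neighbor antiferromagnet into a ferromagnet, and replaces $k(x)$ by $(-1)^{x_1+\dots+x_d}k(x)$. Hence a random field destroys Néel order even if $f(\pi,\dots,\pi)=0$, that is, even if it has no weight at the ordering wavevector.

### 3.2. The spectral density may have a gap

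We now drop the positivity of $f$ and consider the regime in which (1.3) predicts a magnetization close to one.

**Theorem 3.3.** *Consider the classical nearest-neighbor ferromagnet, $J(x)=\mathbf 1_{\{x\sim0\}}$, with $d=3$ and $\beta=\infty$. Suppose that Assumptions A hold with $\gamma\ge4$, and that $\int f/\lambda^2<\infty$. Let $\varepsilon\downarrow0$ and $b=b(\varepsilon)\ge0$.*

*(a) If $b=o(\varepsilon^8)$, then $\limsup m(\varepsilon,b)\le n^{-1/2}$.*

*(b) If $b=o(\varepsilon^{12})$ and $\sum_xr(x)^3\ne0$, then $m(\varepsilon,b)\to0$.*

*Proof.* See Section 7.2. ∎

**Remarks.**

1. Since $m(0,0)=1$, the magnetization is discontinuous at $\varepsilon=0$. Case (a) comes from the second chaos and case (b) from the third.
2. One has $\sum_xr(x)^3=\int f\,(f*f)$. This is nonzero exactly when three frequencies in $\{f>0\}$ sum to zero. It is the case, for instance, when $f>0$ on more than half of the torus.
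3. When $f$ vanishes on a set of positive measure, we do not prove that $m(\varepsilon,0)=0$ at fixed $\varepsilon$. This remains open.

## 4. The chaos decomposition

Fix $\varepsilon>0$. For $\ell\ge1$ and $b\ge0$, set $B=\Lambda_\ell$, $\eta=\varepsilon h+be_1$, and
$$X_z=F_{B+z}(\eta),\qquad M^{\ell,b}_x=|B|^{-1}\sum_{z\in x+B}\nabla_xF_{B+z}(\eta),$$
where $\nabla_x$ is the gradient in $\eta_x$.

Since $f$ is positive on an open set, the restriction of $h$ to a finite set has a density. As $F_B$ is Lipschitz (Lemma 8.1), the gradients exist almost surely and the chain rule applies, also when $\beta=\infty$; see [10, Section 1.2]. The field $M^{\ell,b}$ is stationary and bounded by one. By convexity,
$$\mathbb EM_0^{\ell,b}\cdot e_1\longrightarrow p'(b)\quad\text{as }\ell\to\infty,\quad\text{whenever }p\text{ is differentiable at }b. \tag{4.1}$$

**Definition 4.1.** A *profile at $b$* is a stationary field $M$ such that $M_0$ is the weak limit in $L^2$ of a sequence $M_0^{\ell_t,b_t}$ with $b_t\to b$.

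Let $R_\theta$ be the rotation by $\theta$ in the plane $(e_1,e_2)$, and let $P$ be the orthogonal projection on this plane. The group $\Gamma=\{I,R_{\pi/2},R_\pi,R_{-\pi/2}\}$ acts on $W$ by rotating every $W_{j,y}$. Given a profile $M$, define
$$D_x=M_x-\frac14\sum_{R\in\Gamma}R^{-1}M_x\circ R,\qquad V_{j,y}=\varepsilon\sum_xk_j(x-y)D_x. \tag{4.2}$$
The field $D$ measures the failure of $M$ to rotate with the disorder. Note that
$$\mathbb ED_0=P\,\mathbb EM_0. \tag{4.3}$$

Index the scalar Gaussian variables by $i=(j,y,a)$, where $1\le a\le n$, and write $V_i=V^a_{j,y}$. For a finitely supported multi-index $\alpha=(\alpha_i)$, let $H_\alpha$ be the normalized product of Hermite polynomials of degrees $\alpha_i$. These form an orthonormal basis of $L^2$, and $H_\alpha$ lies in the chaos of order $|\alpha|=\sum\alpha_i$.

Let $\operatorname{supp}\alpha\subset\mathbb Z^d$ be the set of sites involved in $\alpha$. Translations act freely on nonzero multi-indices. Let $\mathcal A$ be a set of representatives of the orbits, each with $0$ in its support.

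**Proposition 4.2.** *For every profile there are translation invariant coefficients $(c_\alpha)_{\alpha\ne0}$ such that*
$$V_i=\sum_{\alpha:\,\alpha_i\ge1}\sqrt{\alpha_i}\;c_\alpha H_{\alpha-1_i}\qquad\text{for all }i. \tag{4.4}$$
*They satisfy*
$$\Sigma^2:=\sum_{\alpha\in\mathcal A}c_\alpha^2\le\sum_{\alpha\in\mathcal A}|\alpha|c_\alpha^2=\sum_j\|V_{j,0}\|_2^2<\infty. \tag{4.5}$$
*In particular, $\Sigma=0$ if and only if $V=0$.*

*Proof.* Suppose first that $M=M^{\ell,b}$, and put $X_z^\circ=X_z-\frac14\sum_{R\in\Gamma}X_z\circ R$. The chain rule gives $|B|^{-1}\sum_z\partial_iX_z^\circ=V_i$. This series converges absolutely because $k$ is summable. Define
$$c_\alpha=|B|^{-1}\sum_z\mathbb E[X_z^\circ H_\alpha].$$
By Gaussian integration by parts, the series converges and
$$c_\alpha=\alpha_i^{-1/2}\,\mathbb E[V_iH_{\alpha-1_i}]\qquad\text{whenever }\alpha_i\ge1.$$
This is (4.4), and translation invariance is clear.

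The map $M_0\mapsto V_i$ is linear and bounded on $L^2$. Hence every $c_\alpha$ converges along a weakly convergent sequence, and these properties hold for all profiles. Finally $\|V_i\|_2^2=\sum_\alpha\alpha_ic_\alpha^2$, and summing over the indices $i$ at the origin gives (4.5). ∎

The terms with $|\alpha|=1$ contribute $\varepsilon^2f(0)|\mathbb ED_0|^2$ to $\Sigma^2$. This is the Imry–Ma term, and it vanishes for anticorrelated fields.

Let $\mathcal F_L$ be the $\sigma$-field generated by the $W_{j,y}$ with $y\in\Lambda_L$. Our free energy difference is
$$G_L=\sum_{\alpha\neq0:\ \operatorname{supp}\alpha\subset\Lambda_L}c_\alpha H_\alpha,\qquad \|G_L\|_2^2\le|\Lambda_L|\Sigma^2 .$$
When $M=M^{\ell,b}$, we have
$$G_L=|B|^{-1}\sum_z\mathbb E[X_z^\circ\mid\mathcal F_L], \tag{4.6}$$
the series converging absolutely in $L^2$ by the Gaussian Poincaré inequality. For a general profile, $G_L$ is the weak limit of such expressions. In both cases $\sum_{R\in\Gamma}G_L\circ R=0$.

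## 5. Preliminary results

Put $\bar\gamma=\min(\gamma,4)$. Constants denoted by $C$ do not depend on $\varepsilon$, $b$, $L$ or the profile.

### 5.1. An upper bound

We use the two opposite twists of [1]. A local rotation of $h$ would change its law, so we rotate the noise $W$ instead.

**Proposition 5.1.** *For every profile at $b$ and every $L\ge1$ there is a random variable $Y_L\ge0$ such that $G_L\le Y_L$ and*
$$\|Y_L\|_2\le C\big(L^{d-2}+\varepsilon L^{d-\bar\gamma/2}+bL^d\big),\qquad \operatorname{Var}Y_L=o(L^d)\ \text{ as }L\to\infty.$$

*Proof.* Suppose first that $M=M^{\ell,b}$. For $\theta\in\{\pi/2,\pi\}$, set
$$a_x=\theta\min\big(1,(2-\|x\|/L)_+\big),\qquad W^\pm_{j,y}=R_{\pm a_y}W_{j,y},\qquad \eta^\pm=\eta(W^\pm).$$
Since $R_t+R_{-t}-2I=-2(1-\cos t)P$, we have
$$R_{-a_x}\eta_x^++R_{a_x}\eta_x^--2\eta_x=-\varepsilon\rho_x-2b(1-\cos a_x)e_1,$$
where
$$\rho_x=\sum_{j,y}2\big(1-\cos(a_x-a_y)\big)\,k_j(x-y)\,PW_{j,y}. \tag{5.1}$$
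Lemma 8.1(b) therefore gives
$$2X_z(W)-X_z(W^+)-X_z(W^-)\le\sum_{x\in B+z}E_x^\theta,$$
with
$$E_x^\theta=\sum_y|J(x-y)|(a_x-a_y)^2+ba_x^2+\varepsilon|\rho_x| .$$

On $\Lambda_L$ we have $a=\theta$. Outside $\Lambda_L$, the rotations preserve the law of the noise. Hence $\Psi_z=\mathbb E[X_z\mid\mathcal F_L]$ satisfies
$$2\Psi_z-\Psi_z\circ R_\theta-\Psi_z\circ R_{-\theta}\le\sum_{x\in B+z}\mathbb E[E_x^\theta\mid\mathcal F_L].$$
Now $\mathbb E[X_z^\circ\mid\mathcal F_L]$ equals $1/4$ of the left-hand side at $\theta=\pi/2$, plus $1/8$ of the left-hand side at $\theta=\pi$. Summing over $z$ and using (4.6), we obtain
$$G_L\le Y_L:=\sum_x\mathbb E\big[E_x^{\pi/2}+E_x^\pi\mid\mathcal F_L\big].$$

The variable $Y_L$ does not depend on $\ell$ and is continuous in $b$. The inequality thus passes to weak limits. The deterministic terms in $Y_L$ sum to at most $C(L^{d-2}+bL^d)$, and the remaining term is estimated in Lemma 8.2. ∎

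### 5.2. Asymptotic behavior of $G_L$

The next proof is the usual truncation argument for Hermite expansions, as in [3].

**Proposition 5.2.** *For every profile, $|\Lambda_L|^{-1/2}G_L$ converges in law to $\mathcal N(0,\Sigma^2)$.*

*Proof.* Let $\mathcal A'\subset\mathcal A$ be finite and $U=\sum_{\alpha\in\mathcal A'}c_\alpha H_\alpha$. The field $U\circ\tau_z$ is centered, finitely dependent and uncorrelated. By the central limit theorem for finitely dependent fields [11], $|\Lambda_L|^{-1/2}\sum_{z\in\Lambda_L}U\circ\tau_z$ converges in law to $\mathcal N(0,\sum_{\mathcal A'}c_\alpha^2)$.

For $\alpha\in\mathcal A$, the translate $\operatorname{supp}\alpha+z$ can lie in $\Lambda_L$ only if $z\in\Lambda_L$. It does so for all but $O_\alpha(L^{d-1})$ such $z$. By orthogonality,
$$\limsup_{L\to\infty}|\Lambda_L|^{-1}\Big\|G_L-\sum_{z\in\Lambda_L}U\circ\tau_z\Big\|_2^2\le\sum_{\alpha\in\mathcal A\setminus\mathcal A'}c_\alpha^2 .$$
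Let $\mathcal A'$ increase to $\mathcal A$. ∎

**Corollary 5.3.** *Under Assumptions A, every profile at $b=0$ satisfies $V=0$.*

*Proof.* Since $d\le\bar\gamma\le4$, Proposition 5.1 gives $\mathbb EY_L\le KL^{d/2}$ for some constant $K$. By Chebyshev's inequality,
$$\mathbb P\big(G_L>(K+1)L^{d/2}\big)\le\mathbb P\big(Y_L-\mathbb EY_L>L^{d/2}\big)\longrightarrow0.$$
By Proposition 5.2 this forces $\Sigma=0$, and hence $V=0$. ∎

**Corollary 5.4.** *Let $d=3$, $\gamma\ge4$ and $\varepsilon,b\in(0,1]$. Let $U$ be a smooth function of finitely many noise variables, with $U$ and its gradient in $L^2$. Then, for every index $i$ and every profile at $b$,*
$$|\mathbb E[V_iU]|\le C_{U,i}\,b^{1/4}.$$

*Proof.* From $G_L\le Y_L$ and $\sum_RG_L\circ R=0$ we get $|G_L|\le\sum_RY_L\circ R$. Hence $\|G_L\|_2\le C(L+bL^3)$.

Choose $K$ such that $\Lambda_K$ contains the site of $i$ and all the sites on which $U$ depends. If $L\ge2K$, every multi-index supported in $\Lambda_K$ has at least $L^3$ translates supported in $\Lambda_L$, and at most $|\Lambda_K|$ supported in $\Lambda_K$. Therefore
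$$\|G_K\|_2\le C_KL^{-3/2}\|G_L\|_2\le C_K\big(L^{-1/2}+bL^{3/2}\big).$$
Taking $L=\max(2K,\lceil b^{-1/2}\rceil)$ gives $\|G_K\|_2\le C_Kb^{1/4}$. Finally, by (4.4) and the Cauchy–Schwarz inequality,
$$|\mathbb E[V_iU]|\le\|G_K\|_2\big(\|U\|_2^2+\|\partial_iU\|_2^2\big)^{1/2}.\qquad∎$$

## 6. Leading terms at weak disorder

In this section the hypotheses of Theorem 3.3 hold, $\varepsilon\to0$ and $b=o(\varepsilon^8)$. We also assume that $b>0$ and that $p$ is differentiable at $b$.

For a stationary field $\phi$ we write $\phi$ for $\phi_0$. We set $\nabla_i\phi=\phi_{u_i}-\phi_0$, where $u_1,u_2,u_3$ are the lattice unit vectors, and $\Delta\phi=\sum_{y\sim0}(\phi_y-\phi_0)$. Stationarity gives the summation by parts formula
$$\mathbb E[\phi\,(-\Delta\psi)]=\sum_i\mathbb E[\nabla_i\phi\,\nabla_i\psi].$$
Since $\int f/\lambda^2<\infty$, there is a stationary Gaussian field $g=(-\Delta)^{-1}h$.

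### 6.1. Stationary ground states

Choose $z$ uniformly in $B=\Lambda_\ell$. The ground state in $B+z$ is almost surely unique and equals the gradient of $F_{B+z}$. Extend it by $e_1$ outside $B+z$.

Along a subsequence $\ell\to\infty$, the joint law of $W$, $h$ and this configuration converges to a translation invariant law of $(W,h,\sigma)$. Testing against bounded continuous local functions of $W$ shows that $M_x=\mathbb E[\sigma_x\mid W]$ is a profile at $b$. By (4.1), $\mathbb E\sigma^1=m(\varepsilon,b)$.

Put $\Pi=I-\sigma_0\sigma_0^T$. Two further properties pass to the limit. The first is the Euler–Lagrange equation $\Pi(\Delta\sigma+\eta_0)=0$, that is,
$$-\Delta\sigma=\Pi(\varepsilon h+be_1)+q\sigma,\qquad q=\tfrac12\sum_{y\sim0}|\sigma_y-\sigma_0|^2. \tag{6.1}$$
The second is minimality of the energy per site. For every stationary field $\tilde\sigma(W)$ of unit vectors,
$$\mathcal H(\sigma)\le\mathcal H(\tilde\sigma),\qquad\text{where }\ \mathcal H(\sigma)=\tfrac12\|\nabla\sigma\|_2^2-\varepsilon\sum_i\mathbb E[\nabla_ig\cdot\nabla_i\sigma]-b\,\mathbb E\sigma^1. \tag{6.2}$$

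The expansion in part (iii) below is also the one that underlies random-field-induced order [4].

**Proposition 6.1.** *Let $y\sim0$, and let $Z$ be a function of $W$ that does not depend on $\varepsilon$ or $b$.*

*(i) One has $\|\nabla\sigma\|_2=O(\varepsilon)$. If $Z\in L^2$, then $\mathbb E[|Z|\,|\sigma_y-\sigma_0|^2]=o(\varepsilon)$.*

*(ii) If $Z\in L^1$ and $\Phi$ is Lipschitz, then $\mathbb E[Z\Phi(\sigma_0)]=\mathbb EZ\;\mathbb E\Phi(\sigma_0)+o(1)$.*

*(iii) One has $\|\sigma_y-\sigma_0-\varepsilon\Pi(g_y-g_0)\|_2=o(\varepsilon)$.*

*Proof.* (i) Taking $\tilde\sigma=e_1$ in (6.2) gives $\|\nabla\sigma\|_2\le2\varepsilon\|\nabla g\|_2$. Splitting according to whether $|Z|\le K$, the second expectation is at most
$$CK\varepsilon^2+C\varepsilon\|Z\mathbf 1_{\{|Z|>K\}}\|_2 .$$
Since $K$ is arbitrary, it is $o(\varepsilon)$.

(ii) We may assume that $Z$ is bounded. By stationarity and (i),
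$$\mathbb E[Z\Phi(\sigma_0)]=\mathbb E[(Z\circ\tau_x)\,\Phi(\sigma_0)]+O(\|x\|\varepsilon).$$
Average over $x\in\Lambda_K$, let $\varepsilon\to0$, and then let $K\to\infty$ using the mean ergodic theorem for $W$.

(iii) We have $\nabla_i\sigma=\Pi\nabla_i\sigma-\frac12|\nabla_i\sigma|^2\sigma$. By (i), and then by (ii),
$$\begin{aligned}\mathcal H(\sigma)&=\tfrac12\|\nabla\sigma-\varepsilon\Pi\nabla g\|_2^2-\tfrac{\varepsilon^2}2\|\Pi\nabla g\|_2^2+o(\varepsilon^2)\\&=\tfrac12\|\nabla\sigma-\varepsilon\Pi\nabla g\|_2^2-\tfrac{\varepsilon^2}2(n-1)\|\nabla g^1\|_2^2+o(\varepsilon^2).\end{aligned}$$
Let $g^\perp=g-g^1e_1$, and let $\tilde\sigma$ be the normalization of $e_1+\varepsilon g^\perp$. These two vectors differ by at most $\varepsilon^2|g|^2/2$, so
$$\mathcal H(\tilde\sigma)=-\tfrac{\varepsilon^2}2(n-1)\|\nabla g^1\|_2^2+o(\varepsilon^2).$$
Thus (6.2) proves (iii) for $y=u_i$. The case $y=-u_i$ follows by stationarity, because $\sigma_y-\sigma_0\to0$ in probability. ∎

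### 6.2. The second chaos

**Proposition 6.2.** *Let $Q=\mathbb E[\sigma\sigma^T]$ and $A=\mathbb E[\sigma(-\Delta h)^T]$. Then*
$$A=\varepsilon\,r(0)(I-Q)+o(\varepsilon).$$

*Proof.* Summation by parts and Proposition 6.1(iii) give
$$A=\varepsilon\sum_i\mathbb E[\Pi\,\nabla_ig\,\nabla_ih^T]+o(\varepsilon).$$
Now apply Proposition 6.1(ii), noting that $\sum_i\mathbb E[\nabla_ig\nabla_ih^T]=\mathbb E[hh^T]=r(0)I$. ∎

### 6.3. The third chaos

Let $U$ be a bounded, smooth, $O(n)$-invariant function of finitely many noise variables, whose gradient has moments of all orders. Fix $j$ and set
$$U_y=U\circ\tau_y,\qquad v_x=\sum_yk_j(x-y)U_y. \tag{6.3}$$
The field $v$ is bounded and $O(n)$-invariant.

**Proposition 6.3.** *One has*
$$\mathbb E[\sigma\,(-\Delta v)]=\frac{n-1}{2n}\,\varepsilon^2\;\mathbb E\big[v\,\Delta|g|^2\big]\;\mathbb E\sigma+o(\varepsilon^2).$$

*Proof.* Since $v$ is even in $W$, the field $Z=hv$ is centered. Multiplying (6.1) by $v$ gives
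$$\mathbb E[\sigma(-\Delta v)]=-\varepsilon\,\mathbb E[\sigma\sigma^TZ]+\mathbb E[q\sigma v]+O(b). \tag{6.4}$$

*The first term.* As $k$ is summable, the $L^2$ norms of the derivatives of $Z_0$ in the noise variables are summable. The Poincaré and Young inequalities then give
$$\Big\|\sum_x\phi(x)Z_x\Big\|_2^2\le C\sum_x\phi(x)^2$$
for every deterministic $\phi$ of finite support. So $Z$ has a bounded spectral density.

Since $1/\lambda$ is integrable on $\mathbb T^3$, the spectral theorem defines $\zeta_i=\nabla_i(-\Delta)^{-1}Z\in L^2$. It satisfies $\mathbb E[\psi Z]=\sum_i\mathbb E[\nabla_i\psi\,\zeta_i]$ for every jointly stationary field $\psi\in L^2$.

Put $T=\sum_i\nabla_ig\,\zeta_i^T\in L^1$. By isotropy,
$$\mathbb ET=\mathbb E[gh^Tv]=\kappa I,\qquad \kappa=\mathbb E[g^1h^1v].$$
Next,
$$\nabla_i(\sigma\sigma^T)=\nabla_i\sigma\,\sigma^T+\sigma\,\nabla_i\sigma^T+\nabla_i\sigma\,\nabla_i\sigma^T .$$
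Using parts (i) and (iii) of Proposition 6.1, then part (ii) and $\Pi\sigma=0$, we find
$$\mathbb E[\sigma\sigma^TZ]=\varepsilon\,\mathbb E\big[\Pi T\sigma+\sigma\operatorname{tr}(\Pi T)\big]+o(\varepsilon)=\varepsilon\kappa(n-1)\,\mathbb E\sigma+o(\varepsilon).$$

*The second term.* Since $v$ is bounded, Proposition 6.1(iii), (ii) and isotropy give
$$\mathbb E[q\sigma v]=\frac{n-1}2\,\varepsilon^2\sum_{y\sim0}\mathbb E\big[(g^1_y-g^1_0)^2v\big]\;\mathbb E\sigma+o(\varepsilon^2).$$

Insert both expressions into (6.4). The result follows from the identity
$$\Delta\big[(g^1)^2\big]=\sum_{y\sim0}(g^1_y-g^1_0)^2-2g^1h^1$$
and one more use of isotropy. ∎

## 7. Proofs of Theorems 3.1 and 3.3

### 7.1. Proof of Theorem 3.1

Choose points $b_t\downarrow0$ at which $p$ is differentiable. By (4.1) and weak compactness, there is a profile $M$ at $0$, obtained along $(\ell_t,b_t)$, with
$$\mathbb EM_0\cdot e_1=m(\varepsilon,0).$$
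By Corollary 5.3, $V=0$.

We first show that $D_0$ is deterministic. Fix $\alpha\ne0$ and a coordinate $a$, and put $u(x)=\mathbb E[D_x^aH_\alpha]$. The translates of $H_\alpha$ are orthonormal, so $u\in\ell^2(\mathbb Z^d)$ by Bessel's inequality. The identity $V=0$ gives
$$\sum_xk_j(x-y)u(x)=0\qquad\text{for all }j,y.$$
Hence $f|\hat u|^2=0$. Since $f>0$ almost everywhere, $u=0$. All the nonconstant Hermite coefficients of $D_0$ thus vanish. By (4.3), $D_0=P\,\mathbb EM_0$ almost surely.

We next evaluate this constant where the field is large. Let $\hat h=h_0/|h_0|$ and $\Omega_K=\{|h_0|>K\}$. This event is $\Gamma$-invariant and has positive probability. Since $\hat h\circ R=R\hat h$, the variable $D_0$ is unchanged if $M_0$ is replaced by $M_0-\hat h$ in (4.2). Lemma 8.1(c) and dominated convergence then give
$$\big|\mathbb E[\mathbf 1_{\Omega_K}D_0]\big|\le2\limsup_t\mathbb E\big[\mathbf 1_{\Omega_K}|M_0^{\ell_t,b_t}-\hat h|\big]\le2\,\mathbb E\big[\mathbf 1_{\Omega_K}\,\omega(\varepsilon|h_0|)\big].$$
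Dividing by $\mathbb P(\Omega_K)$, we get
$$m(\varepsilon,0)\le|P\,\mathbb EM_0|\le2\sup_{w>\varepsilon K}\omega(w).$$
Letting $K\to\infty$ proves that $m(\varepsilon,0)=0$.

It remains to prove (3.1). As a function of $W$, the free energy in $\Lambda_L$ is Lipschitz with constant $O(|\Lambda_L|^{1/2})$. By Gaussian concentration and the Borel–Cantelli lemma, almost surely
$$|\Lambda_L|^{-1}F_{\Lambda_L}(\varepsilon h+be)\longrightarrow p(b)$$
for all rational $b$ and all $e\in\{\pm e_1,\dots,\pm e_n\}$. Boundary conditions change the free energy by $O(L^{d-1})$, uniformly.

Write $\bar\sigma$ for the average of the spins in $\Lambda_L$. Given $\delta>0$, choose a rational $b>0$ with $p(b)-p(0)<\delta b/2$. If $\beta<\infty$, Markov's inequality gives, uniformly in $\partial$,
$$\big\langle\mathbf 1_{\{e\cdot\bar\sigma>\delta\}}\big\rangle^\partial_{\Lambda_L}\le\exp\big(-\beta|\Lambda_L|(\delta b/2-o(1))\big).$$
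If $\beta=\infty$, every minimizer satisfies $b\,e\cdot\bar\sigma\le p(b)-p(0)+o(1)$. In both cases (3.1) follows. ∎

### 7.2. Proof of Theorem 3.3

Since $m$ is nondecreasing in $b$, we may increase $b$ slightly and assume that $b>0$ and that $p$ is differentiable at $b$. Section 6 then applies.

For any stationary field $\phi\in L^2$ of functions of $W$, stationarity and (4.2) give
$$\mathbb E\Big[D_0\sum_yk_j(-y)\phi_y\Big]=\varepsilon^{-1}\,\mathbb E[V_{j,0}\,\phi_0]. \tag{7.1}$$

(a) Since $h\circ R=Rh$, we have
$$\mathbb E[D_0(-\Delta h)^T]=A-\frac14\sum_{R\in\Gamma}R^{-1}AR .$$
The $(1,1)$ entry of this matrix is $(A_{11}-A_{22})/2$. Apply (7.1) with $\phi=-\Delta W^1_j$ and sum over $j$. Corollary 5.4 then gives
$$A_{11}-A_{22}=O(b^{1/4}/\varepsilon)=o(\varepsilon).$$
By Proposition 6.2, $Q_{11}-Q_{22}\to0$.

The same argument applies with the plane $(e_1,e_a)$ in place of $(e_1,e_2)$, for every $a\geq 2$. As $Q$ has trace one, we conclude that
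$$m(\varepsilon,b)^2\le Q_{11}\longrightarrow1/n.$$

(b) Consider the $O(n)$-invariant elements of the second chaos
$$\Xi_j=\sum_xk_j(x)\,(\Delta|g|^2)_x .$$
With $f_g=f/\lambda^2$, they satisfy
$$\sum_j\|\Xi_j\|_2^2=2n\int f\lambda^2\,(f_g*f_g).$$
This integral is positive, because $\int f\,(f*f)=\sum_xr(x)^3\ne0$ and $f_g$ is positive wherever $f$ is.

Choose $j$ and $K$ such that the quadratic polynomial $\Xi'=\mathbb E[\Xi_j\mid\mathcal F_K]$ is nonzero, and take $U=\tanh\Xi'$ in (6.3). Then
$$\mathbb E\big[v\,\Delta|g|^2\big]=\mathbb E[U\,\Xi_j]=\mathbb E[\Xi'\tanh\Xi']>0,$$
and this number does not depend on $\varepsilon$ or $b$.

Since $v$ is $\Gamma$-invariant, $\mathbb E[\sigma^1\Delta v]=\mathbb E[D_0^1\,\Delta v]$. By (7.1) with $\phi=\Delta U$ and Corollary 5.4, this is $O(b^{1/4}/\varepsilon)=o(\varepsilon^2)$. Proposition 6.3 now gives $m(\varepsilon,b)=\mathbb E\sigma^1\to0$. ∎

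## 8. Technical lemmas

The first lemma contains all that Sections 4, 5 and 7.1 use about the spin system, apart from its symmetries and finite range.

**Lemma 8.1.** *The following hold for every finite $B$.*

*(a) $F_B$ is convex, and $|F_B(\eta)-F_B(\eta')|\le\sum_x|\eta_x-\eta'_x|$.*

*(b) For all fields $\eta,\eta^+,\eta^-$ and all angles $(a_x)$,*
$$2F_B(\eta)-F_B(\eta^+)-F_B(\eta^-)\le\sum_{x,y\in B}|J(x-y)|(a_x-a_y)^2+\sum_{x\in B}\big|R_{-a_x}\eta_x^++R_{a_x}\eta_x^--2\eta_x\big|.$$

*(c) There is a bounded continuous function $\omega$, independent of $B$ and tending to $0$ at infinity, such that*
$$\Big|\nabla_xF_B(\eta)-\frac{\eta_x}{|\eta_x|}\Big|\le\omega(|\eta_x|)$$
*whenever the gradient exists and $\eta_x\ne0$.*

*Proof.* The map $H\mapsto\beta^{-1}\log\operatorname{tr}e^{-\beta H}$ is convex and $1$-Lipschitz for the supremum norm, or the operator norm in the quantum case. So is its limit as $\beta\to\infty$. Since $w\cdot\sigma_x$ has norm $|w|$, this gives (a).

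For (b), the substitution $\sigma_x\mapsto R_{\pm a_x}\sigma_x$ is a measure-preserving change of variables, or a unitary conjugation. It transforms $H_B^{\eta^\pm}$ into
$$H^\pm=-\sum_{\{x,y\}}J(x-y)\,\sigma_x\cdot R_{\pm(a_y-a_x)}\sigma_y-\sum_x(R_{\mp a_x}\eta_x^\pm)\cdot\sigma_x .$$
By convexity and the Lipschitz bound, the left-hand side of (b) is at most the norm of $H^++H^--2H_B^\eta$. To bound this norm, use $R_t+R_{-t}-2I=-2(1-\cos t)P$, the inequality $2(1-\cos t)\le t^2$, and the fact that $\sigma_x\cdot P\sigma_y$ has norm at most $2$.

For (c), let $\varphi(w)$ be the free energy of a single spin in a field of length $w$. Then $\varphi(0)=0$ and $\varphi(w)/w\to1$ as $w\to\infty$. Let $\eta^0$ be $\eta$ with $\eta_x$ replaced by $0$. By convexity, and by cutting the bonds at $x$,
$$\eta_x\cdot\nabla_xF_B(\eta)\ge F_B(\eta)-F_B(\eta^0)\ge\varphi(|\eta_x|)-C .$$
As $|\nabla_xF_B|\le1$, we may take $\omega(w)^2=\min\{4,\;2-2(\varphi(w)-C)/w\}$. ∎

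**Lemma 8.2.** *The field $\rho$ defined in (5.1) satisfies*
$$\sum_x\|\rho_x\|_2\le CL^{d-\bar\gamma/2},\qquad \operatorname{Var}\sum_x|\rho_x|=o(L^d).$$

*Proof.* We have $|a_x-a_y|\le\pi\min(1,\|x-y\|/L)$, and therefore
$$\|\rho_x\|_2^2\le2\sum_y|k(x-y)|^2(a_x-a_y)^4\le CL^{-\bar\gamma}.$$
So the sites of $\Lambda_{4L}$ contribute at most $CL^{d-\bar\gamma/2}$.

If $\|x\|>4L$, only the sites $y\in\Lambda_{2L}$ contribute to $\rho_x$, and they satisfy $\|x-y\|\ge\|x\|/2$. Hence
$$\sum_{\|x\|>4L}\|x\|^\gamma\|\rho_x\|_2^2\le CL^d .$$
Since $\sum_{\|x\|>4L}\|x\|^{-\gamma}\le CL^{d-\gamma}$, the Cauchy–Schwarz inequality bounds the remaining sum by $CL^{d-\gamma/2}$.

For the variance, put $\delta_L=\sum_z|k(z)|\min(1,\|z\|/L)^2$, which tends to $0$. The gradient of $\sum_x|\rho_x|$ with respect to $W_{j,y}$ has norm at most
$$w_y=\sum_x|k(x-y)|(a_x-a_y)^2 .$$
We have $\sup_yw_y\le C\delta_L$. Since $a$ is supported in $\Lambda_{2L}$, we also have $\sum_yw_y\le CL^d\delta_L$. The Gaussian Poincaré inequality bounds the variance by $CL^d\delta_L^2$. ∎

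**Lemma 8.3.** *If $\sum_x\|x\|^4|r(x)|<\infty$, then $f=\sum_{j=1}^N|\hat k_j|^2$ for some real filters with $\sum_x\|x\|^4|k(x)|^2<\infty$.*

*Proof.* We use the Fefferman–Phong lemma [6, 7]: a nonnegative function on $\mathbb R^d$ with bounded derivatives up to order four is a finite sum of squares of $C^{1,1}$ functions.

Apply it to the periodic extension of $f$, and localize with a smooth partition $\sum\chi_i^2=1$ of the torus. This gives $f=\sum_j\psi_j^2$ with real $\psi_j\in C^{1,1}(\mathbb T^d)\subset H^2(\mathbb T^d)$.

Let $\psi_j'$ and $\psi_j''$ be the even and odd parts of $\psi_j$. Since $f$ is even,
$$f=\sum_j\big(|\psi_j'|^2+|\mathrm i\psi_j''|^2\big).$$
The functions $\psi_j'$ and $\mathrm i\psi_j''$ are Fourier transforms of real sequences, and they belong to $H^2(\mathbb T^d)$. ∎

## References

1. M. Aizenman and J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. *Comm. Math. Phys.* 130 (1990), 489–528.
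2. M. Aizenman, R. L. Greenblatt and J. L. Lebowitz. Proof of rounding by quenched disorder of first order transitions in low-dimensional quantum systems. *J. Math. Phys.* 53 (2012), 023301.
3. P. Breuer and P. Major. Central limit theorems for non-linear functionals of Gaussian fields. *J. Multivariate Anal.* 13 (1983), 425–441.
4. N. Crawford. Random field induced order in low dimension. arXiv:1203.5808.
5. P. Dario, M. Harel and R. Peled. Quantitative disorder effects in low-dimensional spin systems. arXiv:2101.01711.
6. C. Fefferman and D. H. Phong. On positivity of pseudo-differential operators. *Proc. Natl. Acad. Sci. USA* 75 (1978), 4673–4674.
7. P. Guan. $C^2$ a priori estimates for degenerate Monge–Ampère equations. *Duke Math. J.* 86 (1997), 323–346.
8. H. Ikeda. Correlated noise and critical dimensions. arXiv:2302.13666.
9. Y. Imry and S.-K. Ma. Random-field instability of the ordered state of continuous symmetry. *Phys. Rev. Lett.* 35 (1975), 1399–1401.
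10. D. Nualart. *The Malliavin Calculus and Related Topics*, second edition. Springer, 2006.
11. B. Rosén. A note on asymptotic normality of sums of higher-dimensionally indexed random variables. *Ark. Mat.* 8 (1969), 33–43.
12. M. Schwartz, J. Villain, Y. Shapir and T. Nattermann. Binary fluids in Vycor: anticorrelated random fields. *Phys. Rev. B* 48 (1993), 3095–3099.
13. S. Torquato. Hyperuniform states of matter. *Phys. Rep.* 745 (2018), 1–95.
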